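\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\heat}{\mathsf{T}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Learning arbitrary Gaussian mixtures in singly exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

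\begin{abstract}
We show that every mixture of $k$ Gaussians in $d$ dimensions can be learned to total variation distance $\eps$ with $(2dk)^{O(k)}\eps^{-2.01}$ samples and arithmetic operations. Any constant above $2$ can replace $2.01$. Nothing is assumed about the weights, the separation or the size of the parameters, and covariances may be singular. Earlier algorithms for general covariances were exponential in $d$, doubly exponential in $k$, or, for well-conditioned mixtures, of complexity $d^{\poly(k/\eps)}$. The new bound matches the $d^{\Omega(k)}$ statistical query lower bound up to the constant in the exponent, and it is nearly optimal in $\eps$. We also give a proper learner of complexity $(2dk/\eps)^{O(k)}$.

The main ingredient is an inequality on the line. If a signed combination of $n$ Gaussians has $O(n)$ small moments, then its wide and narrow parts are small separately. The bound is nearly linear in the size of the moments, and the loss is only singly exponential in $n$.
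\end{abstract}

\tableofcontents

\section{Introduction}

Estimating a Gaussian mixture from samples is a problem that Pearson~\cite{Pea94} posed in 1894 and that Dasgupta~\cite{Das99} brought into the study of algorithms. We consider its most general form. The components may overlap or be degenerate, and the goal is a hypothesis that is close to the mixture in total variation.

\paragraph{Density estimation for general mixtures}
For $k$ components in $\R^d$ and error $\eps$, the number of samples needed is $\widetilde\Theta(kd^2/\eps^2)$, but the estimator that attains this bound takes time exponential in $kd^2$~\cite{ABH20}. For each fixed $k$, polynomial time is possible~\cite{MV10,BS10}. The best bound of this kind, due to Bakshi, Diakonikolas, Jia, Kane, Kothari and Vempala~\cite{BDJ22}, has the form $d^{O(k)}(1/\eps)^{f(k)}$. The exponent $f(k)$ is recorded in~\cite{CKS25} as roughly $k^{k^2}$, so the time is doubly exponential in $k$ even for constant $\eps$.

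Chen, Kontonis and Shah~\cite{CKS25} avoided the double exponential with a diffusion model. Their algorithm takes time $d^{\poly(k\tau/\eps)}$ under three assumptions: all weights are at least $1/\poly(k)$; all covariances have eigenvalues in $[\alpha,\beta]$; and all parameters lie in a ball of radius $R$. Here $\tau=(\beta/\alpha)\log R$. The time is exponential in $1/\eps$ and in the condition number.

In the other direction, for $d\ge\poly(k)$, a statistical query algorithm that achieves constant error needs either $2^{d^{\Omega(1)}}$ queries or queries of precision $d^{-\Omega(k)}$~\cite{DKS17}. This suggests the following target.

\begin{center}
\emph{Can every mixture of $k$ Gaussians be learned in time $d^{O(k)}\poly(1/\eps)$?}
\end{center}

\noindent We prove that it can whenever $k\le\poly(d)$, which includes the whole range of the lower bound. For larger $k$ there is an additional factor $k^{O(k)}$.

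\subsection{Our results and techniques}

\begin{definition}[Gaussian mixture]
A \emph{$k$-mixture} on $\R^d$ is a distribution $\cM=\sum_i\lambda_i\cN_i$ with at most $k$ components $\cN_i=\cN(\mu_i,Q_i)$. The weights $\lambda_i>0$, the means $\mu_i\in\R^d$ and the covariances $Q_i\succeq0$ are arbitrary.
\end{definition}

We count operations on real numbers at unit cost (Section~\ref{sec:notation}). The \emph{cost} of an algorithm is its number of samples plus its number of operations. All constants hidden in $O(\cdot)$ are absolute.

\begin{theorem}[Density estimation]\label{thm:main}
Let $\eps\in(0,1)$ and $\gamma\in(0,1]$. There is an algorithm of cost
\[
N=(2dk)^{O(k/\gamma)}\,\eps^{-2-\gamma}
\]
that, given samples from any $k$-mixture $\cM$ on $\R^d$, outputs with probability at least $0.8$ a sampler for a distribution $\widehat\cM$ with $\TV(\cM,\widehat\cM)\le\eps$. A draw from the sampler takes at most $N$ operations in expectation.
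\end{theorem}

The hypothesis is, up to clipping and normalization, a sum of at most $k$ Gaussians multiplied by polynomials. Since $\Omega(\eps^{-2})$ samples are necessary, the exponent of $1/\eps$ is optimal up to $\gamma$. At a higher cost in $\eps$, the hypothesis can be a $k$-mixture itself.

\begin{theorem}[Proper learning]\label{thm:proper}
There is an algorithm of cost $(2dk/\eps)^{O(k)}$ that, given samples from any $k$-mixture $\cM$ on $\R^d$, outputs with probability at least $0.8$ a $k$-mixture $\widehat\cM$ with $\TV(\cM,\widehat\cM)\le\eps$.
\end{theorem}

\begin{center}
\begin{tabular}{llll}
\toprule
 & Time & Assumptions & Proper\\
\midrule
\cite{ABH20} & $2^{kd^2\,\mathrm{polylog}(dk/\eps)}$ & none & yes\\
\cite{BDJ22} & $d^{O(k)}(1/\eps)^{f(k)}$, $f(k)\approx k^{k^2}$ & none & yes\\
\cite{CKS25} & $d^{\poly(k\tau/\eps)}$ & conditioning, radius, weights & no\\
Theorem~\ref{thm:main} & $(2dk)^{O(k)}\eps^{-2.01}$ & none & no\\
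Theorem~\ref{thm:proper} & $(2dk/\eps)^{O(k)}$ & none & yes\\
\bottomrule
\end{tabular}
\end{center}

Both theorems follow from a result on individual components.

\begin{theorem}[Recovering the components]\label{thm:components}
Let $w,\rho\in(0,1]$. There is an algorithm of cost
\[
\bigl(2dk\log(e/w)/\rho\bigr)^{O(k)}\,w^{-2}
\]
that, given samples from any $k$-mixture on $\R^d$, outputs at most $k$ Gaussians. With probability at least $0.9$, each of them is within Hellinger distance $\rho$ of a component, and each component of weight at least $w$ is within Hellinger distance $\rho$ of one of them.
\end{theorem}

The exponent of $1/\rho$ must grow with $k$ even on the line~\cite{MV10,HP15}. The exponent of $1/w$ does not grow, and this is what makes Theorem~\ref{thm:main} possible.

\paragraph{What is not proved}
We do not obtain a proper learner of cost $(2dk)^{O(k)}\poly(1/\eps)$. We do not analyze bit complexity, and we do not treat adversarial corruptions; \cite{BDJ22} does both. The lower bound of~\cite{DKS17} concerns statistical query algorithms, so it is evidence of optimality in $d$ and not a proof for all algorithms.

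\subsection{Related work}

\paragraph{Spherical mixtures}
For a common identity covariance, quasi-polynomial algorithms are given in~\cite{DK20,GKL25}, and a polynomial one for means in a small ball in~\cite{DK25}. Recently Do and Dao~\cite{DD26} obtained polynomial time for arbitrary means. He and Cheng~\cite{HC26} obtained a proper learner with the sharp rate for fixed $k$ and bounded means. These results rely on the common covariance.

\paragraph{Moments and sign changes}
Kalai, Moitra and Valiant~\cite{KMV10} and Moitra and Valiant~\cite{MV10} count zeros along the heat flow to show that $4k-2$ moments identify a univariate mixture. Lemma~\ref{lem:signs} is a version of their count, and it rests on the classical variation-diminishing property of the Gaussian kernel~\cite{Kar68}. Their quantitative bounds need separated components and weights that are bounded below. Bounds without separation are known for a common variance~\cite{WY20,DWYZ23}. Theorem~\ref{thm:split} allows unequal variances, arbitrary weights and arbitrarily close components. Its proof by duality is, to our knowledge, new.

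\paragraph{Algorithmic ideas from earlier work}
Projecting on a random direction and on small perturbations of it comes from~\cite{KMV10,MV10}. Splitting a mixture along a direction in which a component is thin appears in~\cite{MV10,BDJ22}. Li and Schmidt~\cite{LS17} fit univariate mixtures by solving polynomial inequalities. Reweighting by a Gaussian function is used in~\cite{BV08,LLM21}, and warm starts along a decreasing noise schedule in~\cite{GKL25}. Crude estimates followed by a polynomial fit form the plan of~\cite{CKS25}, and local polynomial expansions of the density appear in~\cite{LLM21,DD26}. The determinant argument of Section~\ref{sec:fit} is modeled on barycentric spanners~\cite{AK08}.

\section{Technical overview}

\subsection{Splitting a mixture on the line}
Let $f$ be the difference of two univariate $k$-mixtures whose first $4k-2$ moments nearly agree. Cut its components at a variance level $\sigma$, and let $u$ be the part above the cut, deconvolved by $\cN(0,\sigma)$. We want to show that $u$ is small.

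Multiplying $u$ by a positive function does not change its signs. If $u$ were large compared with the moments of $f$, some such multiplication would cancel those moments exactly. The result would be a nonzero measure with at most $4k-2$ sign changes that annihilates all polynomials of that degree, which is impossible. The argument handles all components below the cut at once.

It follows that two mixtures with close moments put nearly the same mass, first moment and second moment in each cell of a grid in the (mean, variance) plane. We only need the components to stay away from the grid lines, and a random shift ensures this. Finite differences in the direction of projection then lift the statement to $\R^d$.

\subsection{Removing the conditioning assumption}
Multiplying a $k$-mixture by a Gaussian function gives exactly another combination of $k$ Gaussians, in which the far components have negligible weight. So a component can be learned accurately once we know an ellipsoid of roughly its shape.

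We find such ellipsoids by adding Gaussian noise and halving its variance repeatedly. If a component is still thin after logarithmically many halvings, we enclose it in a slab and compute new coordinates from the samples in the slab. Each slab excludes one more component, so fewer than $k$ slabs suffice.

\subsection{From crude components to an accurate density}
We run Theorem~\ref{thm:components} with $w$ about $\eps/k$, but only with accuracy $\rho=(2dk)^{-O(1/\gamma)}$. The ratio between a component and its estimate then has a Hermite expansion that converges fast enough for about $\eps^{-\gamma}$ coefficients to suffice. Fitting these coefficients is a linear problem.

\subsection{Why the exponents do not compound}
Two mechanisms lead to doubly exponential bounds. The first is the search for a scale at which all components are either extremely close or far apart; see~\cite[Section 2]{CKS25}. We need no such scale, since components in one cell may be at any distance from each other. The second is recursive clustering, in which each level must be accurate enough for the sample size of the next. Our slabs serve only to choose coordinates from polynomially many points. Every moment is computed from the original mixture, so clustering errors never enter it.

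\section{Preliminaries and the reduction to component recovery}

\subsection{Notation and basic facts}\label{sec:notation}

The letters $C$ and $c$ denote large and small absolute constants that may change between occurrences. For a signed measure, $\|\cdot\|_1$ is the total variation norm. An \emph{operation} is an arithmetic operation, comparison, square root, exponential or logarithm, or a draw of a uniform or standard Gaussian variable. The linear algebra below needs only Gaussian elimination and Cholesky factorization.

A \emph{partial mixture} has weights that sum to at most $1$. A sample from it equals a symbol $\bot$ with the remaining probability, and all functions vanish at $\bot$.

The Hellinger distance is given by $H(P,P')^2=1-\int\sqrt{dP\,dP'}$. It is a metric, it is invariant under injective affine maps, and $\TV\le\sqrt2H$. Gaussians with different supports are at distance $1$.

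\begin{fact}\label{fact:hell}
Let $G=\cN(0,I)$, $G'=\cN(\mu,Q)$ and $\Delta=\|\mu\|+\|Q-I\|_F$. Then $H(G,G')\le C\Delta$. There is an absolute constant $c_0\in(0,1)$ such that $H(G,G')\le c_0$ implies $\Delta\le\min\{1/2,\,CH(G,G')\}$.
\end{fact}

\begin{proof}
If $q_j$ are the eigenvalues of $Q$, then
\[
-\log(1-H^2)=\tfrac12\sum_j\log\frac{1+q_j}{2\sqrt{q_j}}+\tfrac14\mu^\top(I+Q)^{-1}\mu .
\]
The $j$-th summand is $\Theta((q_j-1)^2)$ for $q_j\in[1/2,3/2]$ and is $\Omega(1)$ otherwise.
\end{proof}

The same formula computes $H$ between any two Gaussians with a common support.

\begin{fact}[{\cite[Theorem 1.1]{Ren92}}]\label{fact:ren}
Whether $s\ge2$ polynomial inequalities of degree at most $D\ge2$ in $n$ real variables have a common solution can be decided with $(sD)^{O(n)}$ operations.
\end{fact}

Let $J$ be a set of components of a partial mixture. A list of Gaussians is \emph{$\rho$-accurate for $J$} if every member is within Hellinger distance $\rho$ of some component of the mixture, and every component in $J$ is within $\rho$ of some member.

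\begin{lemma}\label{lem:lists}
\emph{(Pruning)} A $\rho$-accurate list can be reduced to a $3\rho$-accurate list with at most $k$ members. \emph{(Voting)} From several lists, more than half of which are $\rho$-accurate for $J$, one can compute a list that is $3\rho$-accurate for $J$. Both steps take polynomial time.
\end{lemma}

\begin{proof}
To prune, keep a maximal sublist with pairwise distances above $2\rho$. No two of its members are within $\rho$ of the same component. To vote, keep a member of any list if more than half of the lists have a member within $2\rho$ of it. Such a member is within $2\rho$ of a member of an accurate list. Conversely, every member of an accurate list that is within $\rho$ of a component in $J$ is kept.
\end{proof}

If an earlier step has failed and pruning leaves more than $k$ members, we keep any $k$ of them. The cost bounds therefore hold in every run.

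\subsection{Learning the mixture from a list of components}

We now derive the two learning theorems from Theorem~\ref{thm:components} and the next two statements, which are proved in Section~\ref{sec:fit}.

\begin{lemma}[Polynomial approximation]\label{lem:hermite}
Let $t\in(0,1]$, and let $G,G'$ be Gaussians with $H(G,G')\le ct^2$. For every $m\ge0$ there is a polynomial $P$ of degree at most $m$ with $\E_GP^2\le2$ and $\|G'-PG\|_1\le2t^{m+1}$.
\end{lemma}

\begin{proposition}[Fitting a linear family]\label{prop:fit}
Let $\cM,\cG$ be distributions on $\R^d$, and let $\psi:\R^d\to\R^D$ be measurable with $\E_\cG\|\psi\|^2\le D^2$. Put $f_\alpha=\ip{\alpha,\psi}\,\cG$ for $\alpha\in\R^D$. Let $\zeta\in(0,1)$ and $A=D\log(eD/\zeta)$. With $\poly(A)\zeta^{-2}$ samples from $\cM$ and $\cG$, evaluations of $\psi$ and operations, one can compute a strictly convex quadratic function $\Phi$ such that the following holds with probability at least $0.9$. If
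\[
\|\alpha^*\|\le2,\qquad\|\cM-f_{\alpha^*}\|_1\le\zeta,\qquad\Phi(\alpha)\le\Phi(\alpha^*),
\]
then $\|\cM-f_\alpha\|_1\le CA\zeta$ and $\|\alpha\|\le CA$.
\end{proposition}

Given the list $G_1,\dots,G_L$ from Theorem~\ref{thm:components}, we take $\cG=\frac1L\sum_jG_j$ and $\chi_j=dG_j/d\cG\le L$. These ratios can be evaluated even for singular Gaussians. At a point $x$, take the support of least dimension that contains $x$, and compare the densities of the $G_j$ with that support, setting the other $\chi_j$ to zero. This support is unique $\cG$-almost everywhere. If it is not unique or does not exist, set all $\chi_j(x)=0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove the bound $(2dk)^{O(k/\gamma)}\eps^{-2-O(\gamma)}$ for $\gamma\le1/8$. Set
\[
\zeta=\Bigl(\frac{c\gamma\eps}{k^2}\Bigr)^{1/(1-2\gamma)},\qquad t=(2dk)^{-1/\gamma},\qquad m=\Bigl\lfloor\frac{\log(4/\zeta)}{\log(1/t)}\Bigr\rfloor .
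\]
Run Theorem~\ref{thm:components} with $w=\zeta/2k$ and $\rho=ct^2$. Since $\log(e/w)^{Ck}\le(Ck/\gamma)^{Ck}(e/w)^\gamma$, this has the required cost.

Let the coordinates of $\psi$ be the functions $\chi_jh$, where $j\le L$ and $h$ ranges over the orthonormal Hermite polynomials of $G_j$ of degree at most $m$. Each coordinate has second moment at most $L\le D$ under $\cG$. The number of coordinates is
\[
D\le k(d+1)^m\le k(4/\zeta)^\gamma .
\]
Drop the components of weight below $w$, and approximate each of the others by Lemma~\ref{lem:hermite}. This gives $\alpha^*$ with $\|\alpha^*\|\le\sqrt2$ and $\|\cM-f_{\alpha^*}\|_1\le kw+2t^{m+1}\le\zeta$.

Apply Proposition~\ref{prop:fit}, and let $\alpha$ minimize $\Phi$. Here $A=O(k^2\gamma^{-1}\zeta^{-2\gamma})$. So this step also has the required cost, and $\|\cM-f_\alpha\|_1\le\eps/4$.

Finally, let $r$ be $\ip{\alpha,\psi}$ clipped to the interval $[0,U]$, where $U=CA^4/\eps$. Clipping at $0$ does not increase the distance to $\cM$. Clipping at $U$ removes mass at most $\E_\cG\ip{\alpha,\psi}^2/U\le\eps/4$. Hence $\|\cM-r\cG\|_1\le\eps/2$, and the normalization $\widehat\cM$ of $r\cG$ has $\|\cM-\widehat\cM\|_1\le\eps$. Rejection sampling from $\cG$ produces $\widehat\cM$ in at most $2U$ trials in expectation.
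\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Set $\zeta=c\eps^2/k^4$, and run Theorem~\ref{thm:components} with $w=\zeta/4k$ and $\rho=\zeta/8$. Take $\psi=(\chi_1,\dots,\chi_L)$, so that $f_\alpha=\sum_j\alpha_jG_j$. Consider the $(2k/\eps)^{O(k)}$ probability vectors whose entries are multiples of $1/\lceil16k/\zeta\rceil$. One of them, $\alpha^*$, has $\|\cM-f_{\alpha^*}\|_1\le2kw+2\sqrt2\rho+\zeta/16\le\zeta$. Minimize $\Phi$ over these vectors. By Proposition~\ref{prop:fit}, the error is at most $Ck\zeta\log(ek/\zeta)\le\eps$.
\end{proof}

\section{Moment stability on the line}\label{sec:line}

Throughout this section,
\[
f=\sum_{i=1}^na_i\,\cN(\mu_i,s_i),\qquad u_\sigma=\sum_{i:\,s_i>\sigma}a_i\,\cN(\mu_i,s_i-\sigma),
\]
where the $a_i$ are real and the $s_i\ge0$ are variances. We identify $u_\sigma$ with its density.

\begin{theorem}[Splitting inequality]\label{thm:split}
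Suppose that $\sum_i|a_i|\le2$, $|\mu_i|\le1$ and $s_i\le1$, and that
\[
\Bigl|\int x^j\,df\Bigr|\le\delta\le1/e\qquad\text{for }0\le j\le2n-2 .
\]
Put $\Lambda=\log(1/\delta)$. If $|\sigma|\le2$, $\eta\in(0,1]$ and no $s_i$ lies in $(\sigma,\sigma+\eta)$, then
\[
\|u_\sigma\|_1\le(2n\Lambda/\eta)^{Cn}\,\delta .
\]
\end{theorem}

By merging terms, we may assume that the pairs $(\mu_i,s_i)$ are distinct and that all $a_i\ne0$.

\subsection{Counting sign changes}

Call a finite signed measure $g$ with finite moments \emph{$r$-signed} if there is a real polynomial $P$ of degree at most $r$ such that $Pg$ is a nonzero nonnegative measure. We call $P$ a \emph{witness}. Since $\int P\,dg>0$, the moments of $g$ of degree at most $r$ cannot all vanish.

\begin{lemma}\label{lem:signs}
Let $g$ be $r$-signed.
\begin{enumerate}
\item[(a)] If $g$ has no atom at $\mu$, then $g+a\,\cN(\mu,0)$ is $(r+2)$-signed.
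\item[(b)] For $t>0$, the measure $g*\cN(0,t)$ is $r$-signed.
\item[(c)] If $g$ has a density and $(\mu_1,s_1),\dots,(\mu_l,s_l)$ are distinct with $0\le s_i\le\sigma$, then $g*\cN(0,\sigma)+\sum_{i\le l}a_i\cN(\mu_i,s_i)$ is $(r+2l)$-signed.
\end{enumerate}
Moreover, a combination of $l\ge1$ distinct Gaussians with nonzero coefficients is $(2l-2)$-signed.
\end{lemma}

\begin{proof}
For (a), multiply the witness by $(x-\mu)^2$.

For (b), divide the witness $P$ by its positive irreducible quadratic factors, so that all its roots are real. The density of $g*\cN(0,t)$ at $x$ is a positive multiple of $F(x/t)$, where $F(y)=\int e^{yz-z^2/2t}\,g(dz)$. We have
\[
P(d/dy)\,F(y)=\int e^{yz-z^2/2t}P(z)\,g(dz)>0 .
\]
For real $b$ we have $(d/dy-b)h=e^{by}(e^{-by}h)'$. So by Rolle's theorem, each linear factor of $P(d/dy)$ lowers the number of real zeros by at most one. Hence $F$ has at most $r$ real zeros. A polynomial with simple roots where the density changes sign, taken with the right sign, is a witness.

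For (c), follow $g*\cN(0,\sigma-s)+\sum_{s_i\ge s}a_i\cN(\mu_i,s_i-s)$ as $s$ decreases from $\sigma$ to $0$. Between consecutive values $s_i$, this measure is convolved with a Gaussian. At each such value, atoms are added at distinct points to a measure with a density. Apply (a) and (b) in turn. For the last assertion, start instead from the single atom of a component of largest variance, which is $0$-signed.
\end{proof}

\subsection{A test polynomial from duality}

For a polynomial $P$ and $s\in\R$, let $\heat_sP=\sum_j(s/2)^jP^{(2j)}/j!$. Then $\heat_s\heat_t=\heat_{s+t}$. For $s\ge0$ we have $\int P\,d(g*\cN(0,s))=\int\heat_sP\,dg$.

\begin{lemma}\label{lem:dual}
If $u_\sigma\ne0$, there is a nonzero polynomial $R$ of degree at most $2n-2$ with
\[
\int|R|\,|u_\sigma|\,dx\le\int\heat_{-\sigma}R\;df .
\]
\end{lemma}

\begin{proof}
Write $u=u_\sigma$, and let $l\ge1$ be its number of terms. By Lemma~\ref{lem:signs}, $u$ is $(2l-2)$-signed. If $\sigma<0$, then $u=f*\cN(0,-\sigma)$, and any witness for $u$ gives equality. So let $\sigma\ge0$.

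Suppose that no such $R$ exists. Consider the space of polynomials of degree at most $2n-2$ with the norm $\int|R||u|$. The functional $R\mapsto\int\heat_{-\sigma}R\,df$ has norm strictly less than $1$ on this space, because the unit sphere is compact and symmetric. By the Hahn--Banach theorem in $L^1(|u|\,dx)$, there is a function $\phi$ with $\|\phi\|_\infty<1$ such that
\begin{equation}\label{eq:hb}
\int\heat_{-\sigma}R\;df=\int R\,\phi\,u\,dx\qquad\text{whenever }\deg R\le2n-2 .
\end{equation}
Since $1-\phi>0$, the measure $(1-\phi)u$ is $(2l-2)$-signed. By Lemma~\ref{lem:signs}(c),
\[
f'=f-(\phi u)*\cN(0,\sigma)=\bigl((1-\phi)u\bigr)*\cN(0,\sigma)+\sum_{s_i\le\sigma}a_i\cN(\mu_i,s_i)
\]
is $(2n-2)$-signed. But \eqref{eq:hb} with $R=\heat_\sigma P$ shows that $\int P\,df'=0$ for every $P$ of degree at most $2n-2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
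Write $u=u_\sigma$, assume that $u\ne0$, and take $R$ from Lemma~\ref{lem:dual}. Let $\|R\|$ be the sum of the absolute values of its coefficients. In degree at most $2n$ we have $\|P''\|\le4n^2\|P\|$. Hence $\|\heat_{-\sigma}R\|\le e(2n)^{2n}\|R\|$, and
\begin{equation}\label{eq:Ru}
\int|R||u|\le e(2n)^{2n}\|R\|\,\delta .
\end{equation}
We divide the line into three parts.

\emph{The tails.} All variances in $u$ are at most $3$. So with $X=1+\sqrt{6\Lambda}$ we have $\int_{|x|>X}|u|\le4\delta$.

\emph{Near the roots of $R$.} All variances in $u$ are at least $\eta$, so its Fourier transform at $t$ is at most $\min\{\|u\|_1,2e^{-\eta t^2/2}\}$ in absolute value. Split the inversion integral at $|t|=\Xi:=\sqrt{2\Lambda/\eta}$. This gives
\[
\|u\|_\infty\le\frac1{2\pi}\Bigl(2\Xi\|u\|_1+\frac{4\delta}{\eta\Xi}\Bigr)\le\Xi\,(\|u\|_1+\delta).
\]
The real points within $\theta=1/(8n\Xi)$ of a complex root of $R$ form a set of measure at most $1/(2\Xi)$. The integral of $|u|$ over this set is at most $(\|u\|_1+\delta)/2$.

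\emph{The remaining points.} Write $R=b\prod_j(x-z_j)$, so that $\|R\|\le|b|\prod_j(1+|z_j|)$. If $|x|\le X$ and $|x-z_j|\ge\theta$, then $1+|z_j|\le Z|x-z_j|$, where $Z=1+(1+X)/\theta$. Therefore $|R(x)|\ge Z^{-2n}\|R\|$ at all remaining points. By \eqref{eq:Ru}, they contribute at most $e(2nZ)^{2n}\delta$.

Adding the three bounds gives $\|u\|_1\le9\delta+2e(2nZ)^{2n}\delta$. Since $Z=O(n\Lambda/\sqrt\eta)$, the theorem follows.
\end{proof}

\subsection{Stability in each cell of a grid}

Tile the plane by translates $\mathcal I\times[\sigma,\sigma+b)$ of a rectangle, where the interval $\mathcal I$ has length $a$, and $a,b\le1$. Put $\eta'=2\sqrt{b\Lambda}$. Call a point $(\mu,s)\in[-1,1]\times[0,1]$ \emph{interior} if $\mu$ is at distance at least $\eta'$ from the vertical grid lines and $s$ is at distance at least $\eta$ from the horizontal ones.

\begin{corollary}\label{cor:cells}
Let $f$ and $\delta$ be as in Theorem~\ref{thm:split}, and suppose that all $(\mu_i,s_i)$ are interior. Then for every cell $\mathcal C$ and every $j\in\{0,1,2\}$,
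\[
\Bigl|\sum_{i:\,(\mu_i,s_i)\in\mathcal C}a_i\int x^j\,d\cN(\mu_i,s_i)\Bigr|\le(2n\Lambda/\eta)^{Cn}\delta .
\]
\end{corollary}

\begin{proof}
Let $\mathcal C=\mathcal I\times[\sigma,\sigma+b)$ contain some $(\mu_i,s_i)$, so that $|\sigma|\le1$ and $\mathcal I\subseteq[-2,2]$. Theorem~\ref{thm:split} bounds the $L^1$ norm of
\[
g=u_\sigma-u_{\sigma+b}*\cN(0,b)=\sum_{\sigma<s_i<\sigma+b}a_i\,\cN(\mu_i,s_i-\sigma).
\]
Let $p_0=1$, $p_1=x$ and $p_2=x^2+\sigma$. Then $|\int_{\mathcal I}p_j\,g|\le5\|g\|_1$.

For a term of $g$, let $X_i\sim\cN(\mu_i,s_i-\sigma)$. Then $\E\,p_j(X_i)$ is the $j$-th moment of $\cN(\mu_i,s_i)$, and $\E\,p_j(X_i)^2=O(1)$. The probability that exactly one of $X_i,\mu_i$ lies in $\mathcal I$ is at most $2e^{-\eta'^2/2b}=2\delta^2$. By Cauchy--Schwarz, $\int_{\mathcal I}p_j\,g$ differs from the sum in the statement by $O(\delta)$.
\end{proof}

\section{Estimating the components near a reference Gaussian}

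Let $G$ be a nondegenerate Gaussian. A component is \emph{visible from $G$} if, in coordinates in which $G=\cN(0,I)$, its parameters satisfy $\|\mu\|\le1$ and $\frac14I\preceq Q\preceq2I$. The goal of this section is the following statement, in which the other components are arbitrary.

\begin{proposition}\label{prop:refine}
Let $w,\rho,p\in(0,1]$ and $Y=2dk\log(e/w)/\rho$. There is an algorithm \textsc{Refine} of cost $Y^{O(k)}w^{-2}\log^{O(1)}(e/p)$ that is given $G$ and samples from a partial $k$-mixture on $\R^d$. It returns at most $k$ nondegenerate Gaussians. With probability at least $1-p$, the list is $\rho$-accurate for the components of weight at least $w$ that are visible from $G$.
\end{proposition}

\subsection{Bounded mixtures}

We first treat bounded parameters, measuring distances in the norm $\|\mu\|+\|Q\|_F$.

\begin{lemma}\label{lem:bounded}
Let $\cM$ be a partial $k$-mixture with $\|\mu_i\|\le1$ and $Q_i\preceq I$. Let $w,\xi\in(0,1]$, and put $V=2dk\log(e/w)/\xi$ and $\delta=wV^{-C_1k}$ for a large constant $C_1$. Suppose that an oracle returns $\int\ip{v,x}^jd\cM$ to within $\delta/4$, for $\|v\|\le1$ and $j\le4k-2$. With $O(d^2k)$ nonadaptive queries and $V^{O(k)}$ operations, one can compute at most $k$ pairs $(\widehat\mu,\widehat Q)$ such that, with probability at least $0.9$, each pair is within $\xi$ of a component and each component of weight at least $w$ is within $\xi$ of a pair.
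\end{lemma}

\begin{proof}
\emph{A random direction.} Let $v=g/(20\sqrt d)$ with $g\sim\cN(0,I)$, and let $\kappa=c/(d^2k^4)$. With probability at least $0.95$ we have $\|v\|\le1/2$ and, for all $i,j$,
\begin{equation}\label{eq:proj}
|\ip{v,\mu_i-\mu_j}|\ge\kappa\|\mu_i-\mu_j\|,\qquad|v^\top(Q_i-Q_j)v|\ge\kappa\|Q_i-Q_j\|_F .
\end{equation}
Indeed, $\Pr[|\ip{g,y}|\le t]\le t$ for a unit vector $y$. A symmetric matrix $M$ with $\|M\|_F=1$ has an eigenvalue of magnitude at least $d^{-1/2}$. Conditioning on the other coordinates of $g$ in an eigenbasis gives $\Pr[|g^\top Mg|\le t]\le C(t\sqrt d)^{1/2}$. Now use a union bound, and Markov's inequality for $\|v\|$.

\emph{A random grid.} With $\Lambda=\log(1/\delta)$, set
\[
a=\frac{\kappa\xi}{100},\qquad\eta'=\frac a{400k},\qquad b=\frac{\eta'^2}{4\Lambda},\qquad\eta=\frac b{400k},\qquad h=\frac\eta3 .
\]
Shift the grid of $a\times b$ cells uniformly at random. With probability at least $0.98$, every point $(\ip{v,\mu_i},v^\top Q_iv)$ is at distance at least $2\eta'$ from the vertical lines and $2\eta$ from the horizontal lines. We assume these events from now on. If they fail and a step below cannot be carried out, the algorithm returns the empty list.

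Use the directions $v'=v+hy$, where $y$ is $0$, $e_r$ or $e_r+e_s$ for $r,s\in[d]$. They have $\|v'\|\le1$. Replacing $v$ by $v'$ moves each projected mean and variance by at most $3h=\eta\le\eta'$. So in every one of these directions, each projected component is interior and lies in the same cell.

\emph{Fitting on the line.} For each $v'$, we seek a univariate partial mixture of $k$ interior components, with nonnegative weights, whose moments of degree at most $4k-2$ are within $\delta/4$ of the oracle's answers. The true projection is such a mixture. Enumerate the $O(1/ab)^k$ assignments of components to cells. Each gives a system of $O(k)$ polynomial inequalities of degree $O(k)$ in $3k$ bounded variables. By Fact~\ref{fact:ren} and bisection, we find a feasible assignment and locate a solution to within $\delta/k$ in every coordinate.

The difference between this solution and the true projection satisfies Corollary~\ref{cor:cells} with $n=2k$. For a cell $\mathcal C$, let
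\[
W=\sum\lambda_i,\qquad m=\sum\lambda_i\mu_i,\qquad S=\sum\lambda_i(Q_i+\mu_i\mu_i^\top),
\]
where the sums run over the components that project into $\mathcal C$. The fitted components in $\mathcal C$ thus give us $W$, $\ip{v',m}$ and $v'^\top Sv'$ to within $K\delta$, where $K=(4k\Lambda/\eta)^{Ck}$.

\emph{Lifting.} With $\Psi(v')=v'^\top Sv'$, we have
\[
2h^2S_{rs}=\Psi(v+he_r+he_s)-\Psi(v+he_r)-\Psi(v+he_s)+\Psi(v).
\]
First differences give $m$ in the same way. We obtain estimates $\widehat W,\widehat m,\widehat S$ with errors at most $2dK\delta/h^2$ in the Euclidean and Frobenius norms.

Since $\Lambda\le C_1V^2$, we have $2dK/h^2\le(C_1V)^{Ck}$ with $C$ independent of $C_1$. As $V\ge2$, a large $C_1$ makes the errors at most $c\xi w/d$. The number of operations is $V^{O(k)}$.

For each cell with $\widehat W\ge w/2$, output $\widehat\mu=\widehat m/\widehat W$ and $\widehat Q=\widehat S/\widehat W-\widehat\mu\widehat\mu^\top$. There are at most $k$ such cells, and they include every cell that contains a component of weight at least $w$. Each has $W\ge w/4$. Since $\|m\|\le W$ and $\|S\|_F\le(\sqrt d+1)W$, the output is within $\xi/2$ of the mean and covariance of the normalized mixture of the components in the cell. By \eqref{eq:proj}, the means of these components differ by at most $\xi/100$, and so do their covariances. The output is therefore within $\xi$ of each of them.
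\end{proof}

\subsection{Gaussian reweighting}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
Change coordinates so that $G=\cN(0,I)$. Let $A_i=(I+Q_i/4d)^{-1}$. Completing the square in an eigenbasis of $Q_i$, which may be singular, gives
\[
e^{-\|x\|^2/8d}\,\cN(\mu_i,Q_i)=z_i\,\cN(\widetilde\mu_i,\widetilde Q_i),
\]
where
\[
\widetilde\mu_i=A_i\mu_i,\qquad\widetilde Q_i=A_iQ_i,\qquad z_i=(\det A_i)^{1/2}e^{-\mu_i^\top A_i\mu_i/8d}.
\]
Every component has $\widetilde Q_i\preceq4dI$ and $z_i\le e^{-\|\widetilde\mu_i\|^2/8d}$. A visible component has $\|\widetilde\mu_i\|\le1$ and $\frac15I\preceq\widetilde Q_i\preceq2I$. By Jensen's inequality it also has $z_i\ge e^{-(1+2d)/8d}\ge1/2$.

Let $B=C_2Y$ for a large constant $C_2$, so that $B^2\ge16dk$. Let $\cM'$ consist of the reweighted components with $\|\widetilde\mu_i\|\le B$, with weights $\lambda_iz_i$, rescaled by $x\mapsto x/B$. We apply Lemma~\ref{lem:bounded} to $\cM'$ with threshold $w/2$ and accuracy $\xi=c\rho/B^2$. The precision it requires is $\delta\ge w(C_2Y)^{-Ck}$.

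\emph{Answering the queries.} We answer the query $(v,j)$ with the empirical mean of
\[
\varphi(x)=e^{-\|x\|^2/8d}\ip{v,x/B}^j .
\]
Since $B^2\ge4dj$, we have $|\varphi|\le1$. By Hoeffding's inequality, $O(\delta^{-2}\log(2dk))$ samples make all sampling errors at most $\delta/8$ with probability at least $0.9$.

The bias comes from the components with $t=\|\widetilde\mu_i\|/B>1$. With $Z$ standard normal, such a component contributes at most
\[
\lambda_ie^{-B^2t^2/8d}\,\E(t+|Z|)^{j}\le\lambda_ie^{-B^2t^2/8d}(3\sqrt k\,t)^{4k}\le\lambda_i(9k)^{2k}e^{-B^2/8d}.
\]
The last step holds because the middle expression decreases for $t\ge1$. We have $B^2/8d\ge C_2^2\,Yk\log(e/w)/4$. So for large $C_2$ the total bias is at most $\delta/8$.

\emph{Undoing the reweighting.} After scaling back by $B$, the returned pairs have error at most $c\rho$, where $c\le1/40$. Discard a pair unless $\|\widehat\mu\|\le2$ and $\frac18I\preceq\widehat Q\preceq\frac52I$. The estimates of visible components survive. Every surviving pair, and the reweighted component that it approximates, lies in the set $\{\|\widetilde\mu\|\le3,\ \frac1{10}I\preceq\widetilde Q\preceq3I\}$. Apply the inverse of the reweighting,
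\[
(\widetilde\mu,\widetilde Q)\mapsto\bigl((I-\widetilde Q/4d)^{-1}\widetilde\mu,\ (I-\widetilde Q/4d)^{-1}\widetilde Q\bigr).
\]
On that set $\|(I-\widetilde Q/4d)^{-1}\|_{\rm op}\le4$. By the resolvent identity the map is $O(1)$-Lipschitz there, and the covariances it produces are at least $I/10$. By Fact~\ref{fact:hell}, for small $c$ the resulting list is $(\rho/9)$-accurate.

One run succeeds with probability at least $0.8$. Repeat it $O(\log(e/p))$ times, then vote and prune by Lemma~\ref{lem:lists}.
\end{proof}

\section{Finding the reference Gaussians}

In this section we prove Theorem~\ref{thm:components}. We first reach all components inside a known ball, up to a small amount of added noise. We then show how to change coordinates when that noise still matters.

\subsection{Following a noise schedule}

\begin{lemma}\label{lem:anneal}
Let $\rho\le c_0$, let $T\ge0$ be an integer, and let $\cM$ be a partial $k$-mixture. There is an algorithm \textsc{Anneal} that makes at most $k(T+1)$ calls to \textsc{Refine} with accuracy $\rho/3$ and returns at most $k$ nondegenerate Gaussians. If all calls succeed, then, as a list for $\cM*\cN(0,2^{-T}I)$, the output is $\rho$-accurate for the indices $i$ with $\lambda_i\ge w$, $\|\mu_i\|\le1$ and $Q_i\preceq I$.
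\end{lemma}

\begin{proof}
Start with the list $\{\cN(0,I)\}$. For $t=0,\dots,T$, run \textsc{Refine} on $\cM*\cN(0,2^{-t}I)$ from each member of the current list. Prune the union of the outputs to get the next list.

By induction, it suffices to check that for each index $i$ in the statement, $\cN(\mu_i,Q_i+2^{-t}I)$ is visible from a member of the current list. For $t=0$ this is clear. For $t\ge1$, some member $G$ is within $c_0$ of $\cN(\mu_i,Q_i+2^{-t+1}I)$. By Fact~\ref{fact:hell}, in coordinates in which $G$ is standard, this Gaussian has mean of norm at most $1/2$ and covariance between $\frac12I$ and $\frac32I$. Halving the noise shrinks the covariance by a factor of at most $2$.
\end{proof}

\subsection{Changing coordinates with slabs}

We use one elementary estimate.

\begin{lemma}\label{lem:slab}
Let $Z\sim\cN(a,\sigma^2)$ with $|a|+\Gamma\sigma\ge r>0$, where $\Gamma\ge1$. If $h\le r/4$, then $\Pr[|Z|\le h]\le2\Gamma h/r$.
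\end{lemma}

\begin{proof}
If $\sigma\ge r/2\Gamma$, the density is everywhere at most $\Gamma/r$. Otherwise $|a|>r/2$, so $[-h,h]$ is at distance at least $r/4$ from $a$. Then either $\sigma=0$ and the probability is zero, or the density on this interval is at most $4/(r\sqrt{2\pi e})\le1/r$.
\end{proof}

For a large constant $C_3$, set $\rho'=\min\{\rho/6,c_0\}$ and
\[
n=\Bigl\lceil\frac{C_3d^2k^2}{w}\Bigr\rceil,\qquad\beta=\frac1{C_3k^3n},\qquad\Gamma=\sqrt{C_3k^2nd},\qquad h=\frac\beta{2\Gamma\sqrt n},\qquad\theta=\frac{\beta h^2}2 .
\]
Let $T$ be the least integer with $2^{-T}\le c\rho'\theta/\sqrt d$. Thus $T=O(\log(2dk/w\rho))$. The algorithm calls $\textsc{Search}(\R^d,0)$ and prunes the resulting output list.

\begin{framed}
\noindent$\textsc{Search}(\cR,t)$, where $\cR\subseteq\R^d$ is an intersection of $t$ slabs.
\begin{enumerate}
\item Draw $n$ fresh samples, and let $S$ be the multiset of those in $\cR$. If $|S|\le1$, return. If all points of $S$ coincide, add the point mass there to the output and return.
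\item Let $F$ be the affine hull of $S$. Compute an affine map $\Pi:\R^d\to\R^{\dim F}$, bijective on $F$, with $\sum_{x\in S}\Pi x=0$ and $\sum_{x\in S}(\Pi x)(\Pi x)^\top=I$.
\item Run \textsc{Anneal} with parameters $w,\rho',T$. To supply a sample, draw a fresh $x\sim\cM$ and give $\Pi x$ if $x\in F$ and $\bot$ otherwise.
\item For each returned $\cN(\widehat\mu,\widehat Q)$:
\begin{enumerate}
\item If $\widehat Q\succeq\theta I$, add its preimage in $F$ to the output.
\item Otherwise, if $t<k-1$, find a unit vector $v$ with $v^\top\widehat Qv<\theta$. Let $\ell(x)=\ip{v,\Pi x-\widehat\mu}$, and call $\textsc{Search}(\cR\cap\{|\ell|\le h\},\,t+1)$.
\end{enumerate}
\end{enumerate}
\end{framed}

Step 3 does not use $\cR$. A Gaussian gives the affine subspace $F$ probability $0$ or $1$. So the input to \textsc{Anneal} is exactly a partial mixture, made of the components supported in $F$ with their original weights.

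\subsection{Proof of Theorem~\ref{thm:components}}

The recursion tree has at most $k^k$ nodes. Give each call to \textsc{Refine} failure probability $1/(100k^{k+1}(T+1))$. Then all calls succeed with probability at least $0.99$, and the total cost is as claimed. We show that, except on failure events of small total probability, the output list is $2\rho'$-accurate for the components of weight at least $w$. Pruning then finishes the proof.

\paragraph{Every output is close to a component}
Almost surely, two samples coincide only at an atom of $\cM$. So a point mass output in step 1 is a component.

In step 4(a), $\cN(\widehat\mu,\widehat Q)$ is within $\rho'$ of $\cN(\mu,Q+2^{-T}I)$, where $\cN(\mu,Q)$ is the image under $\Pi$ of a component supported in $F$. By Fact~\ref{fact:hell}, $Q+2^{-T}I\succeq\theta I/2$. By the same fact,
\begin{equation}\label{eq:denoise}
H\bigl(\cN(\mu,Q+2^{-T}I),\,\cN(\mu,Q)\bigr)\le C\,2^{-T}\sqrt d/\theta\le\rho' .
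\end{equation}
So the output is within $2\rho'$ of that component.

\paragraph{Every heavy component is found}
Fix $i$ with $\lambda_i\ge w$. We follow a path down the tree and maintain this invariant at depth $t$:
\begin{quote}
$\cN_i(\cR)\ge1-t\beta$, and there is a set $J$ of $t$ indices other than $i$ with $\cN_j(\cR)\le\beta$ for all $j\in J$.
\end{quote}
It holds at the root. At a node that satisfies it, write each of the $n$ fresh samples as $\mu_j+Q_j^{1/2}g$, where $j$ is its label and $g\sim\cN(0,I_d)$. Consider three events.
\begin{enumerate}
\item[(E1)] All samples with label $i$ lie in $\cR$, and no sample with a label in $J$ does.
\item[(E2)] The sum of $(1,g)(1,g)^\top$ over the samples with label $i$ is at least $I_{d+1}$.
\item[(E3)] Every sample has $\|g\|\le\Gamma$.
\end{enumerate}
Event (E1) fails with probability at most $nk\beta$, and (E3) with probability at most $nd/\Gamma^2$. The sum in (E2), divided by $n\lambda_i$, has mean $I$ and expected squared Frobenius deviation at most $2(d+1)^2/(n\lambda_i)$. Also $n\lambda_i\ge2$. By Markov's inequality, the three events hold together with probability at least $1-34/(C_3k^2)$. There are at most $k$ paths, each with at most $k$ nodes. So for large $C_3$ we may assume the events at all these nodes, at a loss of $0.01$ in probability.

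By (E1) and (E2), we have $|S|\ge2$, and every affine function $\ell$ satisfies
\begin{equation}\label{eq:dominate}
\E_{\cN_i}\ell^2\le\sum_{x\in S}\ell(x)^2 .
\end{equation}
Taking the functions $\ell$ that vanish on $F$ shows that $\cN_i$ is supported in $F$. If $F$ is a point, step 1 outputs $\cN_i$. Otherwise let $\cN(\mu,Q)$ be the image of $\cN_i$ under $\Pi$. Taking $\ell(x)=\ip{y,\Pi x}$ in \eqref{eq:dominate}, for all $y$, gives $Q+\mu\mu^\top\preceq I$. By Lemma~\ref{lem:anneal}, some returned $\cN(\widehat\mu,\widehat Q)$ is within $\rho'$ of $\cN(\mu,Q+2^{-T}I)$. If $\widehat Q\succeq\theta I$, then by \eqref{eq:denoise} the output contains a Gaussian within $2\rho'$ of $\cN_i$, and the path ends.

Otherwise, take $v$ and $\ell$ as in step 4(b). By Fact~\ref{fact:hell}, $v^\top Qv\le3\theta/2$ and $\ip{v,\mu-\widehat\mu}^2\le\theta/4$. Hence
\[
\cN_i(|\ell|>h)\le2\theta/h^2=\beta .
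\]
On the other hand, $\sum_{x\in S}\ell(x)^2=1+|S|\ip{v,\widehat\mu}^2\ge1$. So some $x\in S$ has $|\ell(x)|\ge n^{-1/2}$. Its label $j$ is not in $J$, by (E1). Let $\cN(a,\sigma^2)$ be the law of $\ell$ under $\cN_j$. By (E3) and Cauchy--Schwarz, $|a|+\Gamma\sigma\ge n^{-1/2}$; this holds even though $\ell$ depends on the sample. Lemma~\ref{lem:slab} gives
\[
\cN_j(|\ell|\le h)\le2\Gamma h\sqrt n=\beta .
\]
As $\beta<1/2$, we have $j\ne i$. Thus $J\cup\{j\}$ consists of $t+1$ indices other than $i$, which forces $t<k-1$. The recursive call is therefore made, and it satisfies the invariant with $J\cup\{j\}$. The path ends by depth $k-1$, and it can end only by producing the required output. \qed

\section{Approximating and fitting the density}\label{sec:fit}

It remains to prove the two statements used in the reduction.

\subsection{Existence of the polynomial correction}

\begin{proof}[Proof of Lemma~\ref{lem:hermite}]
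The two Gaussians have the same support. In coordinates on it, $G=\cN(0,I)$ and $G'=\cN(\mu,I+M)$, with $\|\mu\|+\|M\|_F\le t^2/2$ by Fact~\ref{fact:hell}. Let $G''=\cN(\mu/t,I+M/t^2)$. Let $\epsilon_j$ be the eigenvalues of $M/t^2$, and let $\nu_j$ be the coordinates of $\mu/t$ in a corresponding eigenbasis. Then $\sum\epsilon_j^2\le1/4$ and $\sum\nu_j^2\le1/4$, so
\[
\E_G\Bigl(\frac{dG''}{dG}\Bigr)^2=\prod_j(1-\epsilon_j^2)^{-1/2}e^{\nu_j^2/(1-\epsilon_j)}\le(4/3)^{1/2}e^{1/2}\le2 .
\]
If $X\sim G''$ and $Z\sim G$ are independent, then $tX+\sqrt{1-t^2}\,Z\sim G'$. So $dG'/dG$ is the image of $dG''/dG$ under the Ornstein--Uhlenbeck operator that multiplies the Hermite part of degree $j$ by $t^j$. Let $P$ be the sum of the Hermite parts of $dG'/dG$ of degree at most $m$. Then $\E_GP^2\le2$, and the remainder has norm at most $\sqrt2\,t^{m+1}$ in $L^2(G)$, hence also in $L^1(G)$.
\end{proof}

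\subsection{Learning the coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:fit}]
For a test function $\phi$ with $|\phi|\le1$, let $a(\phi)=\E_\cG[\phi\psi]$. Then $\int\phi\,df_\alpha=\ip{a(\phi),\alpha}$ and $\|a(\phi)\|\le D$. By Chebyshev's inequality, $D^2/(p\zeta^2)$ fresh samples from $\cG$ estimate $a(\phi)$ to within $\zeta$, except with probability $p$. We make $O(A^2)$ such estimates. With $p=c/A^2$, all of them are accurate with probability at least $0.95$.

\emph{Choosing the tests.} Start with $B=\zeta^2I$, and repeat the following round. Compute a basis $\alpha_1,\dots,\alpha_D$ that is orthonormal for the norm $\|\alpha\|_B^2=\alpha^\top B\alpha$. Note that $\|\alpha_j\|\le1/\zeta$. For each $j$, let $\phi=\mathrm{sign}\ip{\alpha_j,\psi}$ and compute an estimate $\widehat a$ of $a(\phi)$. Then $\ip{\widehat a,\alpha_j}$ is within $1$ of $\|f_{\alpha_j}\|_1$. If $\ip{\widehat a,\alpha_j}\ge1$ for some $j$, record one such pair $(\phi,\widehat a)$ and add $\widehat a\widehat a^\top$ to $B$. Otherwise stop.

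An update multiplies $\det B$ by $1+\sum_j\ip{\widehat a,\alpha_j}^2\ge2$. After $T$ updates, $B\preceq(\zeta^2+4TD^2)I$, and so $2^T\le(1+4TD^2/\zeta^2)^D$. The process therefore stops after $T=O(A)$ updates, and we abort if it runs longer. When it stops, $\|f_{\alpha_j}\|_1\le2$ for all $j$. By Cauchy--Schwarz,
\begin{equation}\label{eq:normB}
\|f_\alpha\|_1\le2\sqrt D\,\|\alpha\|_B\qquad\text{for all }\alpha .
\end{equation}

\emph{Least squares.} Let $(\phi_t,\widehat a_t)$, $t\le T$, be the recorded pairs. From $O(\zeta^{-2}\log(2A))$ samples of $\cM$, compute $y_t$ within $\zeta$ of $\E_\cM\phi_t$ for all $t$, with probability at least $0.95$. Define
\[
\Phi(\alpha)=\zeta^2\|\alpha\|^2+\sum_{t\le T}\bigl(\ip{\widehat a_t,\alpha}-y_t\bigr)^2 .
\]
For $\alpha^*$ as in the statement, $|\ip{\widehat a_t,\alpha^*}-y_t|\le4\zeta$, so $\Phi(\alpha^*)=O(A\zeta^2)$. If $\Phi(\alpha)\le\Phi(\alpha^*)$, the triangle inequality gives
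\[
\|\alpha-\alpha^*\|_B\le\sqrt{\Phi(\alpha)}+\sqrt{\Phi(\alpha^*)}=O(\sqrt A\,\zeta).
\]
By \eqref{eq:normB}, $\|\cM-f_\alpha\|_1=O(A\zeta)$. Finally, $\|\alpha\|\le\sqrt{\Phi(\alpha)}/\zeta=O(\sqrt A)$.
\end{proof}

\end{document}
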